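\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, margin = 2.54cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\begin{document}
\title{The Ultraviolet Threshold for Nelson-Type Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how singular the coupling of a non-relativistic particle to a Bose field with dispersion $\sqrt{k^2 + \mu^2}$ may be, if the ultraviolet cutoff is to be removed by renormalizing the energy. In every dimension $d \geq 2$ the borderline is the form factor $v(k)^2 = \alpha_c|k|^{3 - d}$, where $\alpha_c$ is the best constant in an inequality of Gagliardo-Nirenberg type. Below it, two explicit counterterms produce a self-adjoint limit that is bounded below. Above it, every choice of counterterms that keeps the energy bounded below makes the resolvents tend to zero. In particular, the Nelson model in four space dimensions and the acoustic polaron in the plane exist without cutoff for $\alpha < \alpha_c$, and collapse for $\alpha > \alpha_c$. The proof rests on a lower bound for the energy with a cutoff, valid for all $\alpha < \alpha_c$ and sharp up to logarithms, which we obtain from the Clark-Ocone method of Bley and Thomas.
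\end{abstract}

\section{Introduction}
In 1964 E. Nelson showed that the ultraviolet divergence of a non-relativistic particle coupled to a scalar field in $\R^3$ is cured by adding a constant to the Hamiltonian \cite{N}. This article is about how far that remains true when the coupling is made more singular, or the dimension is changed. We consider
\begin{equation}
H_{\Lambda} \equiv H_0 + A_{\Lambda} + A_{\Lambda}^*, \qquad H_0 \equiv -\frac{\Delta}{2} + \int\omega(k)a_k^{\dagger}a_k\,dk, \qquad A_{\Lambda} \equiv \int v_{\Lambda}(k)e^{ikx}a_k\,dk,
\end{equation}
on $\mathcal{H} = L^2(\R^d)\otimes\mathcal{F}$. Here $d \geq 2$; $\mathcal{F}$ is the symmetric Fock space over $L^2(\R^d)$, with annihilation and creation operators $a_k$, $a_k^{\dagger}$; $\omega(k) = \sqrt{k^2 + \mu^2}$, with $\mu \geq 0$; the form factor $v$ is non-negative and even, with $v^2/\omega$ locally integrable; and $v_{\Lambda}$ is its restriction to $|k| \leq \Lambda$, where $\Lambda \geq 2$. The operator $H_{\Lambda}$ is self-adjoint on the domain of $H_0$, and the bottom $E_{\Lambda}$ of its spectrum is finite. We call the model \emph{renormalizable} if, for suitable numbers $C_{\Lambda}$, the operators $H_{\Lambda} + C_{\Lambda}$ are bounded below uniformly in $\Lambda$ and converge to a self-adjoint operator in the strong resolvent sense.

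To describe what is known, suppose that $v(k)^2$ behaves like $\alpha|k|^{\delta + 2 - d}$ at infinity, so that the self-energy diverges like $\Lambda^{\delta}$. Nelson's model is the logarithmic case $\delta = 0$. It has also been treated with functional integrals, by Gubinelli, Hiroshima and L\H{o}rinczi \cite{GHL}, Bley \cite{B}, and Matte and M\o ller \cite{MM}. Nelson's own method, the Gross transformation, extends to $\delta < 1/2$; see Griesemer and W\"unsch \cite{GW}. Lampart and Schmidt \cite{LS} constructed the Hamiltonian for small $\delta$ by means of interior-boundary conditions. Lampart \cite{L1, L2} later reached all subcritical interactions, but for a field and a particle whose dispersion relations grow at the same rate, which is not the case here. To our knowledge the true range of renormalizability has remained open.

Two models of independent interest have $\delta = 1$. One is Nelson's model, $v^2 = \alpha/\omega$, in $d = 4$. The other is the acoustic polaron, $\mu = 0$ and $v^2 = \alpha|k|$, in $d = 2$. For the latter, the adiabatic scaling argument of Emin and Holstein \cite{EH} suggests that the self-trapping proposed by Toyozawa \cite{T} sets in at a definite coupling. Whether such transitions survive the quantization of the field has long been debated; see the review \cite{GL}.

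Our result is that $\delta = 1$ is the threshold, and that on the threshold there is a sharp transition in $\alpha$. For $f \in H^1(\R^d)$ write $\widehat{\varrho}_f(k) = \int e^{ikx}|f(x)|^2\,dx$, and let $\alpha_c = \alpha_c(d)$ be the largest number such that
\begin{equation}
\alpha_c\int|k|^{2 - d}|\widehat{\varrho}_f(k)|^2\,dk \leq \frac{1}{2}\|\nabla f\|_2^2 \qquad \text{whenever } \|f\|_2 = 1.
\label{eq.critical}
\end{equation}
It is positive, by Ladyzhenskaya's inequality if $d = 2$ and by Hardy's if $d \geq 3$. With $e(k) \equiv k^2/2 + \omega(k)$ and $e(k, q) \equiv (k + q)^2/2 + \omega(k) + \omega(q)$, perturbation theory suggests the coun\-ter\-term $Q_{\Lambda} \equiv Q_{\Lambda}^{(1)} + Q_{\Lambda}^{(2)}$, where
\begin{align}
Q_{\Lambda}^{(1)} & \equiv \int\frac{v_{\Lambda}(k)^2}{e(k)}\,dk,\\
Q_{\Lambda}^{(2)} & \equiv \iint_{|k| \geq 1}\frac{v_{\Lambda}(k)^2v_{\Lambda}(q)^2}{e(k)}\left[\frac{1}{e(k)e(k, q)} + \frac{1}{e(q)e(k, q)} - \frac{1}{e(k)e(q)}\right]dk\,dq.
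\end{align}

\begin{theorem}
\label{thm.main}
\emph{(i)} If $\limsup_{|k| \to \infty}|k|^{d - 3}v(k)^2 < \alpha_c$, the model is renormalizable with $C_{\Lambda} = Q_{\Lambda}$. In particular, $E_{\Lambda} = -Q_{\Lambda} + O(1)$.

\emph{(ii)} If $\liminf_{|k| \to \infty}|k|^{d - 3}v(k)^2 > \alpha_c$, it is not renormalizable. More precisely, $E_{\Lambda} \leq -c\Lambda^2$ for some $c > 0$ and all large $\Lambda$, and $(H_{\Lambda} + C_{\Lambda})^{-1} \to 0$ strongly for any numbers $C_{\Lambda}$ with $H_{\Lambda} + C_{\Lambda} \geq 1$.
\end{theorem}

For power-law form factors this decides every pair $(\delta, \alpha)$ except $(1, \alpha_c)$. We leave that single point open.

The proof starts from the idea by which Bley \cite{B}, following his work with Thomas \cite{BT}, bounded the renormalized Nelson Hamiltonian from below. A square-integrable functional $\mathcal{A}$ of a Brownian motion $X$ has a Clark-Ocone expansion $\mathcal{A} = E(\mathcal{A}) + \int\rho_t\,dX_t$, where $\rho_t$ is the conditional expectation of the Malliavin derivative $D_t\mathcal{A}$ given the path up to time $t$. The exponential supermartingale of $2\rho$ and the Cauchy-Schwarz inequality then give
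\begin{equation}
E\left(e^{\mathcal{A}}\right) \leq e^{E(\mathcal{A})}E\left[\exp\left(2\int|\rho_t|^2\,dt\right)\right]^{1/2}.
\label{eq.supermartingale}
\end{equation}
When $\delta = 1$ no constant factor may be lost, and so we do not apply \eqref{eq.supermartingale} to the whole action. We apply it after freezing a typical configuration of the field. Then $\rho$ is only logarithmically large, and \eqref{eq.supermartingale} is effective at every coupling. Any other configuration is a typical one plus a Cameron-Martin shift, which \eqref{eq.critical} controls with the right constant. The outcome is that $E_K \geq -CK\log^2K$ for all $\alpha < \alpha_c$, whereas dimensional analysis gives only $-CK^2$.

This bound is nearly linear in $K$. It therefore says that, in a state whose field energy exceeds $K^{1 + \kappa}$, all modes below $K$ are harmless, however small $\kappa > 0$ is. We attach to each boson configuration a running scale $S$, such that the field energy exceeds $S^{1 + \kappa}$ while at most $S^{\kappa}$ bosons lie above $S$. Above that scale few bosons are involved, and we can complete the square and extract the counterterms.

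Several ingredients come from elsewhere. The completion of the square is that of \cite{LS}, and the second counterterm arises from it as in \cite{L1}. Cutoffs that depend on the state were used by Glimm \cite{G} and by Gubinelli and Perkowski \cite{GP}. The reduction to independent time blocks is in the spirit of Donsker and Varadhan \cite{DV}. Estimate \eqref{eq.phi.bound} below is related to the sharp integrability theorems for self-intersection local times of Bass and Chen \cite{BC} and of Chen and Rosen \cite{CR}, which we do not use.

Section \ref{sec.bound} contains the lower bound with a cutoff, and Section \ref{sec.limit} the proof of part (i). In Section \ref{sec.models} we prove part (ii) and return to the two models above. The appendix reduces the Feynman-Kac action to one without retardation.

\section{Proof of the Lower Bound with a Cutoff}
\label{sec.bound}
We assume at first that $v(k) = 0$ for $|k| < 1$ and that $v^2/\omega \leq \alpha|k|^{2 - d}$, with $\theta \equiv \alpha/\alpha_c < 1$. It is shown in the appendix that, with $\Omega \equiv \sqrt{K^2 + \mu^2}$,
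\begin{gather}
E_K \geq -\Omega\int_0^{\infty}e^{-y}\,\Phi\left(K\sqrt{y/\Omega}\right)dy,
\label{eq.reduction}\\
\Phi(n) \equiv \log E\left[\exp\left(\alpha\int_{|k| \leq n}|k|^{2 - d}\left|\int_0^1e^{ikX_s}\,ds\right|^2dk\right)\right].
\end{gather}
Here $X$ is $d$-dimensional Brownian motion started at the origin. The function $\Phi$ is increasing, and we shall estimate it for $n \geq 2$. No constant in this section depends on $n$ or $K$.

Let $\xi$ be the centered Gaussian field on $\R^d$ with covariance $2\alpha\int_{|k| \leq n}|k|^{2 - d}e^{ik(x - y)}\,dk$, and denote its law and expectation by $\mathbb{P}$ and $\mathbb{E}$. By Fubini's theorem,
\begin{equation}
e^{\Phi(n)} = \mathbb{E}\,u(\xi), \qquad u(V) \equiv E\left[\exp\left(\int_0^1V(X_s)\,ds\right)\right].
\end{equation}

\subsection{Computation of the Clark-Ocone Expansion}
\begin{lemma}
\label{lem.typical}
For each $r > 0$ there is $C_r$ such that $u(r\xi) \leq \exp(C_r\log^2n)$ with probability at least $1/2$.
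\end{lemma}
\begin{proof}
Almost surely $\xi$ is smooth, and its derivatives grow at most polynomially. Fix such a realization, and let $U_t \equiv \int_0^te^{s\Delta/2}\xi\,ds$. The functional $\mathcal{A} = \int_0^1\xi(X_s)\,ds$ has $D_t\mathcal{A} = \int_t^1\nabla\xi(X_s)\,ds$, and therefore
\begin{equation}
E(\mathcal{A}) = U_1(0), \qquad \rho_t = \nabla U_{1 - t}(X_t).
\end{equation}
For $t \leq 1$, the field $U_t$ is obtained from $\xi$ by the Fourier multiplier $2(1 - e^{-tk^2/2})/k^2 \leq \min(1, 2/k^2)$. Hence $\mathbb{E}\,U_1(0)^2 \leq C$ and $\mathbb{E}|\nabla U_t(x)|^2 \leq C\log n$, and the first derivatives of $\nabla U$ in $(t, x)$ have variance at most $Cn^4$.

For $j \in \mathbb{Z}^d$ let $M_j$ be the supremum of $|\nabla U|$ over $[0, 1]\times(j + [0, 1]^d)$. Dudley's entropy bound gives $\mathbb{E}M_j \leq C\log n$, and by Gaussian concentration $M_j - \mathbb{E}M_j$ exceeds $y$ with probability at most $\exp[-y^2/(C\log n)]$; see \cite{Le} for both facts. We take for $y^2$ a large multiple of $(1 + |j|)\log n$ and sum over $j$. It follows that, with probability at least $1/2$,
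\begin{equation}
U_1(0) \leq C, \qquad |\nabla U_t(x)|^2 \leq C(\log n + |x|)\log n \quad \text{for all } t \leq 1,\ x \in \R^d.
\end{equation}
On this event \eqref{eq.supermartingale}, applied to $r\mathcal{A}$, yields
\begin{equation}
u(r\xi) \leq e^{Cr + Cr^2\log^2n}E\left[\exp\left(2Cr^2\log n\,\sup_{t \leq 1}|X_t|\right)\right]^{1/2}.
\end{equation}
The supremum has Gaussian tails, and the lemma follows.
\end{proof}

\subsection{Estimate on the Shifts}
Let $\|\cdot\|_{\mathcal{C}}$ be the Cameron-Martin norm of $\xi$. If $\|W\|_{\mathcal{C}} < \infty$ and $\nu$ is a probability measure on $\R^d$, then
\begin{equation}
\left(\int W\,d\nu\right)^2 \leq 2\alpha\|W\|_{\mathcal{C}}^2\int_{|k| \leq n}|k|^{2 - d}\left|\int e^{ikx}\,d\nu(x)\right|^2dk.
\label{eq.cm}
\end{equation}
\begin{lemma}
\label{lem.shift}
$u(W) \leq C(1 + n\|W\|_{\mathcal{C}})^{d/2}\exp(\theta\|W\|_{\mathcal{C}}^2/2)$.
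\end{lemma}
\begin{proof}
Put $m = \theta\|W\|_{\mathcal{C}}^2/2$. By \eqref{eq.cm} and \eqref{eq.critical}, every normalized $f$ satisfies
\[
\int W|f|^2 \leq \sqrt{\theta}\,\|W\|_{\mathcal{C}}\|\nabla f\|_2 \leq \tfrac{1}{2}\|\nabla f\|_2^2 + m.
\]
Thus $e^{t(\Delta/2 + W)}$ has norm at most $e^m$ on $L^2$ for $t \leq 1$. Taking for $\nu$ a point mass, we also find that $b \equiv 1 + \|W\|_{\infty} \leq C(1 + n\|W\|_{\mathcal{C}})$.

Let $B$ be the ball $|x| \leq 2\sqrt{b}$. The paths with $X_1 \notin B$ contribute at most $e^bP(X_1 \notin B) \leq 2^{d/2}$ to $u(W)$. The others contribute $(e^{\Delta/2 + W}1_B)(0)$. At time $1/b$ the kernel of the semigroup is at most $e$ times the heat kernel, whose $L^2$ norm is $Cb^{d/4}$. The second contribution is therefore at most $Cb^{d/4}e^m\|1_B\|_2 \leq Cb^{d/2}e^m$.
\end{proof}

\subsection{The Lower Bound}
Choose conjugate exponents $r, r' \in (1, \infty)$ with $r'\theta < 1$, and let $\mathcal{G}$ be the set of all $V$ with $u(rV) \leq \exp(C_r\log^2n)$. By Lemma \ref{lem.typical}, $\mathbb{P}(\mathcal{G}) \geq 1/2$. Borell's inequality \cite{Bo} then states that, for every $j \geq 0$, outside an event of probability $e^{-j^2/2}$ one can write $\xi = V + W$ with $V \in \mathcal{G}$ and $\|W\|_{\mathcal{C}} \leq j$. In that case H\"older's inequality and Lemma \ref{lem.shift} give
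\[
u(\xi) \leq u(rV)^{1/r}u(r'W)^{1/r'} \leq e^{C\log^2n}(1 + nj)^{d/2}e^{r'\theta j^2/2} \equiv m_j.
\]
Consequently $\mathbb{E}\,u(\xi) \leq \sum_{j \geq 1}m_je^{-(j - 1)^2/2}$. The series converges because $r'\theta < 1$, and we obtain
\begin{equation}
\Phi(n) \leq C\log^2(2 + n), \qquad n \geq 0.
\label{eq.phi.bound}
\end{equation}
Inserting this into \eqref{eq.reduction}, we find that $E_K \geq -CK\log^2K$ for $K \geq 2$.

Now let $v$ be as in Theorem \ref{thm.main}(i). There are $k_0 \geq 1$ and $\alpha < \alpha_c$ such that
\begin{equation}
v(k)^2 \leq \alpha|k|^{3 - d}, \qquad |k| \geq k_0.
\label{eq.tail}
\end{equation}
Choose $0 < \varepsilon < 1/3$ with $\alpha < (1 - 3\varepsilon)^2\alpha_c$, and apply what was just proved to the form factor $(1 - 3\varepsilon)^{-1}v1_{|k| \geq k_0}$. By the Cauchy-Schwarz inequality, the interaction with the remaining modes is at least $-\varepsilon H_0 - \varepsilon^{-1}\int_{|k| < k_0}v^2/\omega$. The sign of the interaction is immaterial, since $a_k \mapsto -a_k$ is implemented by a unitary operator. We conclude that, as quadratic forms,
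\begin{equation}
\pm(A_K + A_K^*) \leq (1 - 2\varepsilon)H_0 + CK\log^2K, \qquad K \geq 2.
\label{eq.apriori}
\end{equation}

\section{Proof of the Existence of the Limit}
\label{sec.limit}
In this section $v$ satisfies \eqref{eq.tail}. We fix the exponents
\begin{equation}
\kappa = 0.01, \qquad s = 0.245, \qquad t = 0.27,
\end{equation}
and let $\lambda$ be a large parameter, to be chosen at the end. The notation $a \lesssim b$ means that $a \leq Cb$ with $C$ depending only on $d$, $\mu$ and $v$, and so on neither $\Lambda$ nor $\lambda$. From \eqref{eq.tail}, the local integrability of $v^2/\omega$, and symmetric rearrangement, we have for all $K \geq 2$ and $y \in \R^d$
\begin{equation}
\int_{|k - y| \leq K}\frac{v^2}{\omega}\,dk \lesssim K^2, \qquad \int_{|k| \leq K}\frac{v^2/\omega}{1 + |k - y|^2}\,dk \lesssim \log K, \qquad \int_{|k| \leq K}\frac{v^2}{e(k)}\,dk \lesssim K.
\label{eq.integrals}
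\end{equation}

\subsection{The Running Scale}
We regard a vector of $\mathcal{H}$ as a function of $z = (p, \mathbf{k})$, where $p$ is the momentum of the particle and $\mathbf{k}$ is a finite set of boson momenta. On sets with $j$ elements, the measure $dz$ is Lebesgue measure divided by $j!$. We write $k \in z$ for $k \in \mathbf{k}$, and
\[
z + k \equiv (p - k, \mathbf{k}\cup\{k\}), \qquad z - k \equiv (p + k, \mathbf{k}\setminus\{k\}).
\]
Then $\iint F(z + k, k)\,dk\,dz = \int\sum_{k \in z}F(z, k)\,dz$. For a function $g(k, z)$ we define
\begin{equation}
(A^*[g]\psi)(z) \equiv \sum_{k \in z}v_{\Lambda}(k)g(k, z - k)\psi(z - k),
\end{equation}
so that $A_{\Lambda}^* = A^*[1]$. Let
\[
R(z) \equiv \lambda^{1 + \kappa} + \sum_{k \in z}\omega(k), \qquad L(z) \equiv \frac{p^2}{2} + R(z).
\]
Thus $L = H_0 + \lambda^{1 + \kappa}$. The running scale $S(z)$ is the smallest number $S \geq \lambda$ for which
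\begin{equation}
\sum_{k \in z}\min\left(1, \frac{\omega(k)}{S}\right) \leq S^{\kappa}.
\label{eq.scale}
\end{equation}
When no argument is shown, $R$, $L$ and $S$ are evaluated at $z$. Either $S = \lambda$, or equality holds in \eqref{eq.scale}. Moreover, the left side of \eqref{eq.scale} is non-increasing in $S$, and one more boson raises it by at most $1$. Therefore
\begin{equation}
S^{1 + \kappa} \leq R, \qquad S^{\kappa} \leq S(z + k)^{\kappa} \leq S^{\kappa} + 1.
\label{eq.scale.properties}
\end{equation}
For large $\lambda$ this implies $S(z + k) \leq 2S$, whatever the size of $k$. We use this fact throughout.

Set $w(k, z) \equiv S^{\kappa}(1 + S/\omega(k))$. By \eqref{eq.scale} we have $\sum_{k \in z}w(k, z - k)^{-1} \leq 4$, and so
\begin{equation}
\iint\frac{|\phi(z + k)|^2}{w(k, z)}\,dk\,dz \leq 4\|\phi\|^2.
\label{eq.number}
\end{equation}
Since $\langle\phi, A^*[g]\psi\rangle = \iint\overline{\phi(z + k)}v_{\Lambda}(k)g(k, z)\psi(z)\,dk\,dz$, the Cauchy-Schwarz inequality gives
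\begin{equation}
\|A^*[g]\psi\|^2 \leq 4\int|\psi(z)|^2S^{\kappa}\int\frac{v(k)^2}{\omega(k)}\,(\omega(k) + S)\,|g(k, z)|^2\,dk\,dz.
\label{eq.creation}
\end{equation}
For $0 \leq a \leq 1/2$ let $\mathcal{H}_a$ be the Hilbert space with norm $\|\psi\|_a \equiv \|L^aS^{1/2 - a}\psi\|$. The space $\mathcal{H}_{1/2}$ is the form domain of $H_{\Lambda}$. As $S/L \leq \lambda^{-\kappa}$,
\begin{equation}
\|\psi\|_a \leq \lambda^{-\kappa(b - a)}\|\psi\|_b, \qquad a \leq b.
\label{eq.embedding}
\end{equation}

Call $z$ \emph{slow} if $|p| \leq S(z)$, and \emph{fast} otherwise. We sort the transitions $z \to z + k$ into four classes, with indicator functions $g_0, \ldots, g_3$:
\begin{align*}
g_0 & : \ z + k \text{ slow},\ z \text{ slow}; & g_2 & : \ z + k \text{ fast},\ |k| \leq R^{1/4};\\
g_1 & : \ z + k \text{ slow},\ z \text{ fast}; & g_3 & : \ z + k \text{ fast},\ |k| > R^{1/4}.
\end{align*}
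The square will be completed in the last class only. For this purpose let
\begin{equation}
G \equiv -L^{-1}A^*[g_3] = G^{\flat} + G^{\sharp},
\end{equation}
where $G^{\flat}$ contains the transitions with $|k| \leq L(z)^4$, and $G^{\sharp}$ those with $|k| > L(z)^4$. Note that $G\psi$ vanishes on slow configurations.

\subsection{Estimates on the Four Classes}
The first class is the only one in which the size of the coupling matters.
\begin{lemma}
\label{lem.slow}
For large $\lambda$, and uniformly in $\Lambda$, one has $2|\langle\psi, A^*[g_0]\psi\rangle| \leq (1 - \varepsilon)\|\psi\|_{1/2}^2$.
\end{lemma}
\begin{proof}
We may assume that $\psi$ is non-negative and supported on slow configurations. The left side is then $2\langle\psi, A_{\Lambda}^*\psi\rangle$, and only transitions with $|k| \leq 3S$ contribute to it.

Take a smooth real $f$, supported in $[-1, 1]$, with $\sum_{j \in \mathbb{Z}}f(y - j)^2 = 1$, and put $\psi_j = f(\log S - j)\psi$. We have $0 \leq 1 - \sum_jf(y - j)f(y' - j) \lesssim |y - y'|^2$, and $|\log S(z + k) - \log S| \lesssim S^{-\kappa}$ by \eqref{eq.scale.properties}. Hence
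\[
\langle\psi, A_{\Lambda}^*\psi\rangle - \sum_j\langle\psi_j, A_{\Lambda}^*\psi_j\rangle \lesssim \|\psi\|_{1/2}\,\|L^{-1/2}A^*[S^{-2\kappa}g_0]\psi\| \lesssim \lambda^{-\kappa}\|\psi\|_{1/2}^2.
\]
In the last step we used \eqref{eq.creation} and \eqref{eq.integrals}, which produce the weight $S^{1 - 3\kappa}\log S \lesssim \lambda^{-2\kappa}L$.

In $\langle\psi_j, A_{\Lambda}^*\psi_j\rangle$ the cutoff may be replaced by $K = \min(\Lambda, 3e^{j + 1})$. On the support of $\psi_j$ we have $K\log^2K \lesssim S\log^2S \lesssim \lambda^{-\kappa/2}L$. Thus \eqref{eq.apriori} gives
\[
2\langle\psi_j, A_{\Lambda}^*\psi_j\rangle \leq (1 - 2\varepsilon + C\lambda^{-\kappa/2})\|\psi_j\|_{1/2}^2,
\]
and it remains to sum over $j$.
\end{proof}

\begin{lemma}
\label{lem.emission}
The operators $G$ and $G^{\sharp}$ have norm $\lesssim \lambda^{-1/10}$ on $\mathcal{H}_s$. Furthermore,
\[
\|G^{\flat}\psi\|_t \lesssim \|\psi\|_s, \qquad |\langle\phi, A^*[g_1]\psi\rangle| \lesssim \|\phi\|_{1/2}\|\psi\|_s, \qquad |\langle\phi, A^*[g_2]\psi\rangle| \lesssim \|\phi\|_s\|\psi\|_s.
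\]
\end{lemma}
\begin{proof}
In each case we apply \eqref{eq.creation}, and compare the resulting weight with that of $\|\psi\|_s^2$, which is $L^{0.49}S^{0.51}$.

For $\|G\psi\|_a^2$, with $a = s$ or $t$, the weight is at most a constant times $S^{1 - 2a + \kappa}I_a$, where
\[
I_a = \int\frac{v^2}{\omega}\,(\omega + S)L(z + k)^{2a - 2}g_3(k, z)\,dk.
\]
Since $z + k$ is fast, $L(z + k) \gtrsim \omega + S^2$. For $|k| \leq 4\sqrt{L}$ this gives $(\omega + S)L(z + k)^{2a - 1} \lesssim \omega^{2a} + S^{4a - 1} \lesssim L^a$, and by \eqref{eq.integrals} this region contributes $\lesssim L^a\log L$. For $|k| > 4\sqrt{L}$ we have $L(z + k) \gtrsim k^2 + S^2$, and the integrand is $\lesssim |k|^{4a - 1 - d}$.

As $4s < 1$, it follows that $I_s \lesssim L^s\log L$. This proves the claim for $G$ and $G^{\sharp}$, because $S^{\kappa}L^{-s}\log L \lesssim \lambda^{-1/5}$. The part of $I_t$ with $|k| \leq L^4$ is $\lesssim L^t\log L + L^{4(4t - 1)} \lesssim L^{0.32}$. The weight for $G^{\flat}$ is thus $\lesssim L^{0.32}S^{0.47}$, as required.

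For $\|L^{-1/2}A^*[g_1]\psi\|^2$ we have $|p| > S$ and $|k - p| \leq 2S$. By the second bound in \eqref{eq.integrals} the weight is $\lesssim S^{\kappa}|p|\log|p|$, which suffices when $|p| \leq S^2$. By the first bound, together with $L(z + k) \geq \omega + S$, it is also $\lesssim S^{2 + \kappa}$, which suffices when $|p| > S^2$.

Finally, for $\|L^{-s}S^{s - 1/2}A^*[g_2]\psi\|^2$ the weight is
\[
\lesssim R^{-2s}S^{2s - 1 + \kappa}(R^{1/4} + S)R^{1/2} \lesssim R^{0.26}S^{0.5}. \qedhere
\]
\end{proof}

\subsection{Computation of the First Counterterm}
Completing the square will leave us with the symmetric form
\begin{equation}
\mathcal{T}(\phi, \psi) \equiv Q_{\Lambda}^{(1)}\langle\phi, \psi\rangle - \langle A^*[g_3]\phi, L^{-1}A^*[g_3]\psi\rangle = \langle\phi, \mathcal{D}_{\Lambda}\psi\rangle - \mathcal{X}(\phi, \psi).
\end{equation}
On the right we have separated the terms in which the two operators create the same boson from those in which they create different ones:
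\begin{align}
\mathcal{D}_{\Lambda}(z) & = Q_{\Lambda}^{(1)} - \int\frac{v_{\Lambda}(q)^2g_3(q, z)}{L(z + q)}\,dq,\\
\mathcal{X}(\phi, \psi) & = \iiint\overline{\phi(z + q)}\,\psi(z + k)\,\frac{v_{\Lambda}(k)v_{\Lambda}(q)g_3(k, z + q)g_3(q, z + k)}{L(z + k + q)}\,dk\,dq\,dz.
\label{eq.exchange}
\end{align}

\begin{lemma}
\label{lem.first}
One has $|\mathcal{T}(\phi, \psi)| \lesssim \|\phi\|_t\|\psi\|_s$, and $\mathcal{D}_{\Lambda}$ converges pointwise as $\Lambda \to \infty$.
\end{lemma}
\begin{proof}
We begin with $\mathcal{D}_{\Lambda}$. For $r \geq 1$ let $\ell = p^2/2 + r$, and define
\[
\Sigma_{\Lambda}(p, r) \equiv \int v_{\Lambda}(q)^2\left[\frac{1}{e(q)} - \frac{1}{e(q) + \ell - pq}\right]dq.
\]
The second denominator equals $(p - q)^2/2 + r + \omega(q)$. Let $U \geq k_0 + 4\sqrt{\ell}$. By \eqref{eq.integrals}, the region $|q| \leq U$ contributes $O(U\log U)$. For $|q| > U$, the average of the bracket over $\pm q$ is
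\[
\frac{\ell\,(e(q) + \ell) - (pq)^2}{e(q)\left[(e(q) + \ell)^2 - (pq)^2\right]} = O(\ell|q|^{-4}).
\]
Since $v$ is even, $\Sigma_{\Lambda}$ converges as $\Lambda \to \infty$, and
\begin{equation}
|\Sigma_{\Lambda} - \Sigma_{\min(\Lambda, U)}| \lesssim \ell/U, \qquad |\Sigma_{\Lambda}| \lesssim \sqrt{\ell}\,\log(2 + \ell).
\label{eq.sigma}
\end{equation}
The difference $\mathcal{D}_{\Lambda}(z) - \Sigma_{\Lambda}(p, R)$ is the integral of $v_{\Lambda}(q)^2/L(z + q)$ over the set where $g_3(q, z) = 0$. On this bounded set $|q| \leq R^{1/4}$ or $|q - p| \leq 2S$. Hence $\mathcal{D}_{\Lambda}$ converges, and by \eqref{eq.integrals}
\begin{equation}
0 \leq \mathcal{D}_{\Lambda}(z) - \Sigma_{\Lambda}(p, R) \lesssim R^{1/4}\log R + \min\left\{S^2, (\sqrt{L} + S)\log L\right\}.
\label{eq.diagonal}
\end{equation}
Using $L/S \geq L^{\kappa/(1 + \kappa)}$, we get $|\mathcal{D}_{\Lambda}| \lesssim (\sqrt{L} + S)\log L \lesssim L^{s + t}S^{1 - s - t}$, which is the bound we need.

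We turn to $\mathcal{X}$. By \eqref{eq.number}, it is enough to show that the kernel
\[
S^{s + t - 1}\,\frac{v(k)w(k, z)^{1/2}}{L(z + k)^s}\cdot\frac{1_{\{z + k + q\text{ fast}\}}}{L(z + k + q)}\cdot\frac{v(q)w(q, z)^{1/2}}{L(z + q)^t} \equiv S^{s + t - 1}\beta_s(k)\gamma(k, q)\beta_t(q)
\]
defines a bounded operator on $L^2(\R^d)$, uniformly in $z$. We divide $\R^d$ into shells labelled by $K = S, 2S, 4S, \ldots$. The first is $\{|k| \leq S\}$, and the others are $\{K/2 < |k| \leq K\}$. Restrict $k$ to the shell $K$ and $q$ to the shell $K'$. By the Cauchy-Schwarz inequality, the square of the norm of this block of $\beta_s\gamma\beta_t$ is at most
\[
\left(\sup_q\int\beta_s(k)^2\gamma(k, q)\,dk\right)\left(\sup_k\int\beta_t(q)^2\gamma(k, q)\,dq\right).
\]
Put $L_1 = L(z + k)$ and $L_2 = L(z + k + q)$. Where $\gamma \neq 0$ we have $L_1 + L_2 \gtrsim K'^2 + K$. Indeed, the two particle momenta differ by $q$, while $L_2 \gtrsim S^2$ and $L_1 \geq S + |k|$. Since $2s \leq 1$, it follows that $L_1^{-2s}L_2^{-1} \lesssim (K'^2 + K)^{-2s}(L_1^{-1} + L_2^{-1})$. Then \eqref{eq.integrals} gives
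\[
\int\beta_s(k)^2\gamma(k, q)\,dk \lesssim S^{\kappa}(K'^2 + K)^{-2s}K\log K.
\]
The other integral is treated in the same way. As $s + t + \kappa < 1$, the square of the norm of the block of the full kernel is
\[
\lesssim \frac{KK'}{(K'^2 + K)^{2s}(K^2 + K')^{2t}}\,\log K\log K'.
\]
If $K \geq K'$, the fraction is at most $K^{1 - 4t}K'^{1 - 4s} \leq K^{-0.06}$. If $K' \geq K$, it is at most $K'^{1 - 4s}(K^2 + K')^{1/2 - 2t} \leq K'^{-0.02}$. The norms of the blocks are therefore summable, uniformly in $z$.
\end{proof}

\subsection{Computation of the Second Counterterm}
The vector $G^{\sharp}\psi$ need not stay bounded in $\mathcal{H}_t$, so that Lemma \ref{lem.first} does not control $\mathcal{T}(G^{\sharp}\psi, G^{\sharp}\psi)$. This term can, however, be computed exactly.
\begin{lemma}
\label{lem.second}
There is a real function $\Theta_{\Lambda}(z)$ with $\mathcal{T}(G^{\sharp}\psi, G^{\sharp}\psi) = \langle\psi, \Theta_{\Lambda}\psi\rangle$. The sum $\Theta_{\Lambda} + Q_{\Lambda}^{(2)}$ converges pointwise as $\Lambda \to \infty$, and $|\Theta_{\Lambda} + Q_{\Lambda}^{(2)}| \lesssim \log^2L$.
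\end{lemma}
\begin{proof}
Call $k \in z$ dominant if $|k| > L(z - k)^4$. In that case $g_3(k, z - k) = 1$ automatically. A configuration has at most one dominant boson. The value $(G^{\sharp}\psi)(z)$ is $-v_{\Lambda}(k)\psi(z - k)/L(z)$ if $k$ is dominant in $z$, and is zero if no boson is.

Insert $G^{\sharp}\psi$ into \eqref{eq.exchange}. Where the integrand does not vanish, the dominant boson of $z + k$ must be $k$. For if it were some $l \in z$, then $|l| > |k|^4$, whereas $g_3(k, z + q) = 1$ forces $|k|^4 > R(z + q) \geq |l|$. Likewise $q$ is dominant in $z + q$. The first claim follows, with
\[
\Theta_{\Lambda}(z) = \int_{|k| > L^4}\frac{v_{\Lambda}(k)^2\,\mathcal{D}_{\Lambda}(z + k)}{L(z + k)^2}\,dk - \iint_{\Gamma}\frac{v_{\Lambda}(k)^2v_{\Lambda}(q)^2\,dk\,dq}{L(z + k)L(z + q)L(z + k + q)}.
\]
Here $\Gamma$ is the set where $|k|, |q| > L^4$ and $g_3(k, z + q)g_3(q, z + k) = 1$. We compare this, term by term, with
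\[
-Q_{\Lambda}^{(2)} = \int_{|k| \geq 1}\frac{v_{\Lambda}(k)^2\,\Sigma_{\Lambda}(-k, \omega(k))}{e(k)^2}\,dk - \iint_{|k| \geq 1}\frac{v_{\Lambda}(k)^2v_{\Lambda}(q)^2\,dk\,dq}{e(k)e(q)e(k, q)}.
\]
We have $L(z + k + q) - e(k, q) = L - p(k + q)$, whose modulus is at most $L + 2\sqrt{Le(k, q)}$. The same holds with $q$ omitted. Since $e(k)$ and $e(k, q)$ are at least $|k|$,
\begin{equation}
\frac{L(z + k)}{e(k)},\ \frac{L(z + k + q)}{e(k, q)} = 1 + O(|k|^{-3/8}) \qquad \text{for } |k| > L^4 \text{ and all } q.
\label{eq.ratios}
\end{equation}

\emph{The single integrals.} By \eqref{eq.sigma}, the range $1 \leq |k| \leq L^4$ contributes $O(\log^2L)$. Let $|k| > L^4$. Then $R(z + k) \lesssim |k|$ and $S^2 \leq |k|^{1/2}$, so that \eqref{eq.diagonal} gives
\[
\mathcal{D}_{\Lambda}(z + k) = \Sigma_{\Lambda}(p - k, R + \omega(k)) + O(|k|^{1/2}).
\]
We compare the right side with $\Sigma_{\Lambda}(-k, \omega(k))$, splitting the $q$-integrals at $U = |k|^{9/8}$. Both tails are $O(|k|^{7/8})$, by \eqref{eq.sigma}. The inner parts differ by $O(|k|^{-3/8}U\log U)$, by \eqref{eq.ratios} and \eqref{eq.integrals}. Thus $\mathcal{D}_{\Lambda}(z + k) = \Sigma_{\Lambda}(-k, \omega(k)) + O(|k|^{7/8})$. With \eqref{eq.ratios}, this shows that the two integrands differ by $O(|k|^{-d - 1/8})$, which is integrable.

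\emph{The double integrals.} We bound the integral of the absolute difference of the integrands, with $v$ in place of $v_{\Lambda}$. By symmetry it suffices to consider $|q| \leq |k|$ and $K/2 \leq |k| < K$, for $K = 2, 4, 8, \ldots$. Let $F(k, q) = v(k)^2v(q)^2/[e(k)e(q)e(k, q)]$. By \eqref{eq.integrals},
\[
\int_{K/2 \leq |k| < K}F(k, q)\,dk \lesssim \frac{\log K}{K}\cdot\frac{v(q)^2}{e(q)}.
\]
On $\Gamma$ the integrands differ by $O(|q|^{-3/8}F)$, which contributes $O(K^{-3/8}\log K)$. Outside $\Gamma$ the difference is $F$, and there are three cases.
\begin{itemize}
\item $|q| \leq L^4$. The contribution is $O(\min(1, L^4/K)\log K)$.
\item $L^4 < |q| \leq R(z + k)^{1/4}$. Then $|q| \lesssim K^{1/4}$, and the contribution is $O(K^{-3/4}\log K)$.
\item $|q| > L^4$ and $z + k + q$ is slow. Then $|p - k - q| \leq 4S$ and $e(q) \gtrsim K^2$. The integral of $v(q)^2/e(k, q)$ over such $q$ is $\lesssim S^2 \leq K^{1/2}$, and the contribution is $O(K^{-1/2})$.
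\end{itemize}
The sum over $K$ is $O(\log^2L)$. All the bounds on the integrands are independent of $\Lambda$, and the pointwise limit exists by dominated convergence.
\end{proof}

\subsection{The Limit}
Take $\lambda$ so large that $G$ has norm at most $1/2$ on $\mathcal{H}_s$. For finite $\Lambda$ the operator $L^{-1/2}A_{\Lambda}^*$ is bounded, and its kernel dominates that of $L^{1/2}G$. Hence $G$ maps $\mathcal{H}$ into $\mathcal{H}_{1/2}$, and $1 - G$ is a bijection of $\mathcal{H}_{1/2}$.

Given $\psi \in \mathcal{H}_{1/2}$, put $\psi_0 = (1 - G)\psi$ and $\psi_1 = \psi_0 + G^{\flat}\psi$, so that $\psi = \psi_1 + G^{\sharp}\psi$. Expanding the square, we have
\[
\|\psi_0\|_{1/2}^2 = \|\psi\|_{1/2}^2 + 2\re\langle\psi, A^*[g_3]\psi\rangle + Q_{\Lambda}^{(1)}\|\psi\|^2 - \mathcal{T}(\psi, \psi).
\]
Since $\psi = \psi_0$ on slow configurations, it follows that
\begin{equation}
\langle\psi, (H_{\Lambda} + Q_{\Lambda} + \lambda^{1 + \kappa})\psi\rangle = \|\psi_0\|_{1/2}^2 + 2\re\langle\psi_0, A^*[g_0]\psi_0\rangle + \mathcal{R},
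\label{eq.form}
\end{equation}
where
\begin{align*}
\mathcal{R} \equiv {} & 2\re\langle\psi_0, A^*[g_1]\psi\rangle + 2\re\langle\psi, A^*[g_2]\psi\rangle\\
& + \mathcal{T}(\psi_1, \psi_1) + 2\re\mathcal{T}(\psi_1, G^{\sharp}\psi) + \langle\psi, (\Theta_{\Lambda} + Q_{\Lambda}^{(2)})\psi\rangle.
\end{align*}
By Lemma \ref{lem.emission} and \eqref{eq.embedding}, $\|\psi\|_s + \|\psi_1\|_t \lesssim \|\psi_0\|_t \leq \lambda^{-\kappa/5}\|\psi_0\|_{1/2}$. Lemmas \ref{lem.emission}, \ref{lem.first} and \ref{lem.second} then give $|\mathcal{R}| \lesssim \lambda^{-\kappa/5}\|\psi_0\|_{1/2}^2$.

We now fix $\lambda$, large enough that Lemma \ref{lem.slow} holds and $|\mathcal{R}| \leq (\varepsilon/2)\|\psi_0\|_{1/2}^2$. The right side of \eqref{eq.form} equals $\langle L^{1/2}\psi_0, (1 + B_{\Lambda})L^{1/2}\psi_0\rangle$ for a self-adjoint operator $B_{\Lambda}$ of norm at most $1 - \varepsilon/2$. Therefore $H_{\Lambda} + Q_{\Lambda} \geq -\lambda^{1 + \kappa}$ for all $\Lambda$, and
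\begin{equation}
(H_{\Lambda} + Q_{\Lambda} + \lambda^{1 + \kappa})^{-1} = J_{\Lambda}(1 + B_{\Lambda})^{-1}J_{\Lambda}^*, \qquad J_{\Lambda} \equiv (1 - G)^{-1}L^{-1/2}.
\label{eq.resolvent}
\end{equation}

It remains to let $\Lambda \to \infty$. The operators $J_{\Lambda}$ and $B_{\Lambda}$ are built from those estimated in Lemmas \ref{lem.slow}--\ref{lem.second}, each acting between the weighted spaces indicated there. Two of these, $\mathcal{D}_{\Lambda}$ and $\Theta_{\Lambda} + Q_{\Lambda}^{(2)}$, are uniformly bounded multiplication operators that converge pointwise. The others are uniformly bounded, and have kernels of one sign whose modulus increases with $\Lambda$. By monotone and dominated convergence, all of them converge strongly, together with their adjoints. This property passes to sums, to products, and to the Neumann series for $(1 - G)^{-1}$ and $(1 + B_{\Lambda})^{-1}$.

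Thus \eqref{eq.resolvent} converges strongly to $J(1 + B)^{-1}J^*$, with $\|B\| \leq 1 - \varepsilon/2$. The range of $J$ is the image of $\mathcal{H}_{1/2}$ under an isomorphism of $\mathcal{H}_s$. It is dense in $\mathcal{H}_s$, and hence in $\mathcal{H}$. Therefore $J(1 + B)^{-1}J^*$ is positive and injective, and its inverse is of the form $\widehat{H} + \lambda^{1 + \kappa}$ with $\widehat{H}$ self-adjoint. We have shown that $H_{\Lambda} + Q_{\Lambda} \to \widehat{H}$ in the strong resolvent sense. This convergence also implies $\limsup(E_{\Lambda} + Q_{\Lambda}) \leq \inf\operatorname{spec}\widehat{H}$, and part (i) of Theorem \ref{thm.main} is proved.

\section{Calculations above the Threshold, and for Two Models}
\label{sec.models}
We prove part (ii). The product of a normalized $f \in H^1(\R^d)$ with the optimal coherent state of the modes $1 \leq |k| \leq \Lambda$ gives Pekar's upper bound,
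\begin{equation}
E_{\Lambda} \leq \frac{1}{2}\|\nabla f\|_2^2 - \int_{1 \leq |k| \leq \Lambda}\frac{v(k)^2}{\omega(k)}|\widehat{\varrho}_f(k)|^2\,dk.
\label{eq.pekar}
\end{equation}
By hypothesis there is $\alpha > \alpha_c$ such that $v^2/\omega \geq \alpha|k|^{2 - d}$ for large $k$. By the definition of $\alpha_c$, there are a normalized $f$ and a number $b > 1$ for which
\[
\frac{1}{2}\|\nabla f\|_2^2 < \alpha\int_{1/b \leq |k| \leq b}|k|^{2 - d}|\widehat{\varrho}_f(k)|^2\,dk.
\]
Inserting $(\Lambda/b)^{d/2}f(\Lambda x/b)$ into \eqref{eq.pekar}, we obtain $E_{\Lambda} \leq -c\Lambda^2$ for large $\Lambda$. Inserting instead a Gaussian of width $1/\Lambda$, we obtain $E_{\Lambda} \leq C\Lambda^2 - c\|v_{\Lambda}\|_2^2/\Lambda$. Together these give $\|v_{\Lambda}\|_2^2 \leq C\Lambda|E_{\Lambda}| \leq C|E_{\Lambda}|^{3/2}$.

Let $\psi$ belong to the domain of $H_0$ and have a bounded number of bosons. Then $\|H_{\Lambda}\psi\| = O(1 + \|v_{\Lambda}\|_2) = o(|E_{\Lambda}|)$. If $H_{\Lambda} + C_{\Lambda} \geq 1$, then $C_{\Lambda} \geq |E_{\Lambda}|$, and so
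\[
(H_{\Lambda} + C_{\Lambda})^{-1}\psi = C_{\Lambda}^{-1}\left[\psi - (H_{\Lambda} + C_{\Lambda})^{-1}H_{\Lambda}\psi\right] \to 0.
\]
Such vectors are dense and the resolvents are contractions. This completes the proof of Theorem \ref{thm.main}.

For the acoustic polaron, $|k|^{d - 3}v^2 = \alpha|k|^{d - 2}$. In $d = 3$ it is therefore not renormalizable for any $\alpha > 0$. In $d = 2$ the integral in \eqref{eq.critical} equals $4\pi^2\int|f|^4$. Weinstein \cite{W} showed that the best constant in $\int|f|^4 \leq C\|\nabla f\|_2^2\|f\|_2^2$ is $C = 2/\|\varphi\|_2^2$, where $\varphi$ is the positive radial $H^1$ solution of $\Delta\varphi - \varphi + \varphi^3 = 0$. Hence
\begin{equation}
\alpha_c(2) = \frac{\|\varphi\|_2^2}{16\pi^2} \approx 0.074.
\end{equation}
The continuum limit of the quantized planar model thus has a sharp transition, and it lies exactly at the coupling given by the adiabatic approximation.

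For Nelson's model, $|k|^{d - 3}v^2$ behaves like $\alpha|k|^{d - 4}$. It is renormalizable at all couplings for $d = 2, 3$, as was known, and at no positive coupling for $d \geq 5$. In $d = 4$ the integral in \eqref{eq.critical} equals $4\pi^2\iint|f(x)|^2|f(y)|^2|x - y|^{-2}\,dx\,dy$. Hardy's inequality and a Gaussian trial function then locate the transition in the range
\begin{equation}
\frac{1}{8\pi^2} \leq \alpha_c(4) \leq \frac{1}{2\pi^2}.
\end{equation}

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix A: Reduction to an Action without Retardation}
We derive \eqref{eq.reduction}. When $v_K$ and $v_K/\omega$ are square integrable, integrating out the field gives the Feynman-Kac bound
\begin{equation}
E_K \geq -\limsup_{T \to \infty}T^{-1}\log E\left(e^{\mathcal{A}_T}\right), \qquad \mathcal{A}_T \equiv \frac{1}{2}\int v_K(k)^2\iint e^{-\omega(k)|t - s|}f_k(t)\overline{f_k(s)}\,ds\,dt\,dk,
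\label{eq.fk}
\end{equation}
where $f_k(t) = e^{ikX_t}1_{[0, T]}(t)$. This is standard; the derivation in \cite[Appendix A]{B} uses only the two integrability properties just named.

The Fourier transform of $e^{-\omega|t|}/2$ is $\omega/(\omega^2 + \zeta^2)$. For $\omega \leq \Omega$ this is at most $\omega^{-1}\Omega^2/(\Omega^2 + \zeta^2)$. By Plancherel's theorem and the bound $v^2/\omega \leq \alpha|k|^{2 - d}$,
\[
\mathcal{A}_T \leq \alpha\int_{|k| \leq K}|k|^{2 - d}\int_{\R}\left|\int_0^{\infty}\Omega e^{-\Omega s}f_k(t + s)\,ds\right|^2dt\,dk.
\]
The density $\Omega e^{-\Omega s}$ is the average of the densities $\tau^{-1}1_{[0, \tau]}(s)$ with respect to the probability measure $m(d\tau) = \Omega^2\tau e^{-\Omega\tau}\,d\tau$. We apply Jensen's inequality and write $t = a + j\tau$, with $0 \leq a < \tau$ and $j \in \mathbb{Z}$. This gives
\[
\mathcal{A}_T \leq \int m(d\tau)\int_0^{\tau}\frac{da}{\tau}\sum_jY_{\tau}(a + j\tau), \qquad Y_{\tau}(t) \equiv \frac{\alpha}{\tau}\int_{|k| \leq K}|k|^{2 - d}\left|\int_t^{t + \tau}f_k(s)\,ds\right|^2dk.
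\]
For fixed $\tau$ and $a$ the summands are independent, since each depends only on the increments of $X$ in its own interval. At most $T/\tau$ of the intervals lie inside $[0, T]$, and for each of these $\log E(e^{Y_{\tau}}) = \Phi(K\sqrt{\tau})$ by Brownian scaling. At most two further summands are non-zero, and they are bounded by $CK^2\tau$. The map $Y \mapsto \log E(e^Y)$ is convex, and therefore
\[
\log E\left(e^{\mathcal{A}_T}\right) \leq \int\left[\frac{T}{\tau}\,\Phi(K\sqrt{\tau}) + 2CK^2\tau\right]m(d\tau).
\]
Inserting this into \eqref{eq.fk} and substituting $y = \Omega\tau$, we obtain \eqref{eq.reduction}.

\end{document}
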